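\documentclass[12pt]{article}
\usepackage{amsfonts}
\usepackage{amsmath}

\title{Almost Every Polygon in the Pentagram Zoo Collapses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\startproof{{\bf {\medskip}{\noindent}Proof: }}
\def\endproof{$\spadesuit$ \newline}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}
\def\Pic{\operatorname{Pic}}
\def\res{\operatorname{res}}
\def\dist{\operatorname{dist}}
\def\Div{\operatorname{div}}

\begin{document}
\maketitle

\begin{abstract}
We determine what the planar diagonal maps do to almost every polygon. These maps include the pentagram map and Schwartz's maps $\Delta_k$. Almost every complex polygon collapses exponentially fast to a point, which is an algebraic function of the vertices. Almost every real polygon either collapses or equidistributes along a line, and it collapses in at least one direction of time. For the pentagram map on $n$-gons with $n\geq 7$, both real alternatives have positive probability, and a complex polygon which is generic in the sense of Baire does not collapse. This answers a question of Schwartz and proves Stiegler's collapsing conjecture for closed complex polygons under these maps.
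\end{abstract}

\section{Introduction}

\subsection{Context}

Draw a convex polygon, join each vertex to its second neighbors, and keep the smaller polygon that these diagonals cut out. This is the pentagram map. Schwartz \cite{SCH1} proved that the iterates shrink exponentially fast to a point. Glick \cite{GLICK} found that the point is an eigenvector of an explicit $3\times 3$ matrix, which Aboud and Izosimov \cite{AI} recognized as an infinitesimal monodromy. The other residents of what Schwartz calls the pentagram zoo usually destroy convexity. For the maps $\Delta_k$ he found a substitute, the $k$-birds, and proved that these also shrink to a point \cite{SCH2}.

Both collapse theorems depend on each polygon lying inside the previous one. A polygon chosen at random has no inside. The extensive work on integrability, for instance \cite{OST1}, \cite{OST2}, \cite{SOL}, \cite{WEIN}, \cite{GSTV}, \cite{IK}, needs no convexity. However, it describes orbits modulo projective transformations, and collapse takes place in exactly the directions that this quotient forgets. So the basic geometric question in \cite[\S 1.1]{SCH2}, of what these maps do to an ordinary polygon in the plane, has remained open.

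In the first arXiv version of \cite{SCH2}, in a passage quoted in \cite{STI}, Schwartz asked whether every pentagram orbit, however wild, might collapse to the point predicted by Glick's operator. Stiegler \cite{STI} conjectured from experiments that for a wide class of maps almost every complex polygon collapses. He treated polygons whose projective class is periodic, and he showed that a collapse point, if one exists, is fixed by the infinitesimal monodromy. Zwierzy\'nski \cite{ZWI} analyzed real pentagons, hexagons and Poncelet polygons, whose classes are periodic, and made conjectures about limiting lines for $n\geq 7$.

In this paper we settle the question for almost every polygon, real or complex, and for all the planar diagonal maps.

\subsection{The Maps}

An $n$-{\it gon\/} is a list of points $P_i$, $i\in\Z/n$, in the real or complex projective plane. The $(a,b)$ {\it diagonal map\/} is
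\begin{equation}
T(P)_i=P_iP_{i+a}\cap P_{i+b}P_{i+a+b}.
\end{equation}
We always assume that
\begin{equation}
\label{standing}
a,\ -a,\ b,\ -b \text{ are distinct mod } n, \qquad \gcd(a,b,n)=1.
\end{equation}
Without the first condition the construction degenerates, and without the second the polygon splits into smaller polygons which evolve independently. Note that $n\geq 5$.

The pentagram map is the $(2,1)$ map, the deep diagonal maps are the $(k,1)$ maps, and $\Delta_k$ is the $(k+1,k)$ map. The inverse of $T$ is the $(b,a)$ map, up to a shift of the labels. We write $P^t=T^t(P)$ for $t\in\Z$. {\it Almost every\/} refers to Lebesgue measure on $(\C\P^2)^n$ or on $(\R\P^2)^n$.

\subsection{The Main Results}

We say that $P^t$ {\it collapses\/} if all its vertices converge exponentially fast to one point.

\begin{theorem}
\label{complex}
For almost every complex $n$-gon $P$, the orbit $P^t$ collapses as $t\to+\infty$ and also as $t\to-\infty$.
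\end{theorem}

Over the reals there is one other possibility. We say that $P^t$ {\it sweeps a line\/} $\ell$ if each vertex approaches $\ell$ exponentially fast and is equidistributed with respect to the measure $ds/\pi(1+s^2)$. Here $s$ is a projective coordinate on $\ell$, the same for all the vertices.

\begin{theorem}
\label{real}
Almost every real $n$-gon $P$ has one of three types.
\begin{enumerate}
\item[{\rm I.}] $P^t$ collapses as $t\to+\infty$ and as $t\to-\infty$.
\item[{\rm II.}] $P^t$ collapses as $t\to+\infty$ and sweeps a line as $t\to-\infty$.
\item[{\rm III.}] $P^t$ sweeps a line as $t\to+\infty$ and collapses as $t\to-\infty$.
\end{enumerate}
\end{theorem}

\subsection{The Triangle and the Exponents}

Both theorems come from a more precise one. To each polygon in a dense Zariski open set we attach a complex triangle $E_1,E_2,E_3$ and three real {\it exponents\/} $\lambda_1,\lambda_2,\lambda_3$. The points $E_j$ are found from $P$ by solving a cubic equation. For the pentagram map they are eigenvectors of Glick's operator; see Lemma \ref{glick}. When $P$ is real, complex conjugation permutes them.

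Let $[Z_1:Z_2:Z_3]$ be coordinates in which the $E_j$ are the basis points, and let $[Z_1^*:Z_2^*:Z_3^*]$ be the dual coordinates on lines.

\begin{theorem}
\label{main}
For almost every complex $n$-gon and almost every real $n$-gon, $P^t$ is defined for all $t \in \Z$, and the following hold for all $i$ and all $j\neq k$.
\begin{enumerate}
\item As $t\to\pm\infty$, the vertex $P^t_i$ satisfies
$$\log|Z_j/Z_k|=(\lambda_j-\lambda_k)t+O(\log|t|),$$
and the lines $P^t_iP^t_{i+a}$ and $P^t_iP^t_{i+b}$ satisfy
$$\log|Z^*_j/Z^*_k|=-(\lambda_j-\lambda_k)t+O(\log|t|).$$
\item $\lambda_j=\lambda_k$ if and only if $P$ is real and $E_k=\overline E_j$.
\item In that case, scale the coordinates so that $Z_k=\overline Z_j$ on $\R^3$. Then the values of $Z_j/Z_k$ at $P^t_i$ are equidistributed in the unit circle, in either direction of time.
\end{enumerate}
\end{theorem}

If $\lambda_1>\lambda_2>\lambda_3$, the polygon collapses forward to $E_1$, with its diagonals converging to the line $E_1E_2$, and it collapses backward to $E_3$. If $E_2=\overline E_1$, it collapses to $E_3$ in one direction and sweeps the real line $E_1E_2$ in the other. Thus Theorem \ref{main} implies Theorems \ref{complex} and \ref{real}.

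Here is the idea of the proof. The spectral curve of a closed polygon has a triple point, as Soloviev \cite{SOL} found for the pentagram map. The three coordinates of a vertex are the values of one meromorphic function on the three branches. Their growth rates $\lambda_j$ are the values there of a harmonic function. The main difficulty is to show that these values differ. Over $\C$ one good example is enough, and we get it from the Sylvester--Gallai theory of ordinary lines. Over $\R$ we must treat every component of the space of real spectral curves, and we do this with a monodromy argument.

\subsection{The Exceptions}

The next result shows that the answer to Schwartz's question, taken literally, is negative in two different ways.

\begin{theorem}
\label{sharp}
Let $T$ be the pentagram map and let $n\geq 7$.
\begin{enumerate}
\item Each of the Types {\rm I, II, III} is the type of almost every polygon in some nonempty open set of real $n$-gons.
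\item For $P$ in a dense $G_\delta$ set of complex $n$-gons, the orbit is defined and no vertex of $P^t$ converges as $t\to+\infty$.
\end{enumerate}
\end{theorem}

Stiegler's setting also includes twisted polygons, other dimensions and other valued fields. We do not treat those here.

\subsection{Paper Organization}

\begin{itemize}
\item In \S 2 we describe the spectral curves.
\item In \S 3 we write down the orbit of a generic polygon and define its triangle.
\item In \S 4 we define the exponents and prove Statement 1 of Theorem \ref{main}, together with the complex case of Statement 2.
\item In \S 5 we prove Statements 2 and 3 for real polygons.
\item In \S 6 we prove Theorem \ref{sharp}.
\end{itemize}

\newpage

\section{The Spectral Curves}

\subsection{Goal of the Chapter}

Let $n_a=\gcd(a,n)$ and $n_b=\gcd(b,n)$. These numbers are coprime and at most $n/3$. Define
$$\Lambda=\{(u,v)\in\Z^2:\ ua+vb\equiv 0 \bmod n\},\qquad
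\Gamma=\{(\zeta^a,\zeta^b):\ \zeta^n=1\}.$$
The lattice $\Lambda$ has index $n$ and the group $\Gamma$ has order $n$. By Equation \ref{standing}, each nonzero $(u,v)\in\Lambda$ has $|u|+|v|\geq 3$.

Let $\T=(\C^*)^2/\Gamma$, with identity element $o$. The characters of $\T$ are the monomials $x^uy^v$ with $(u,v)\in\Lambda$. Note that $|x|$, $|y|$, $dx/x$ and $dy/y$ make sense on $\T$.

Let $N=[0,n]^2$ and $N_\Lambda=N\cap\Lambda$. Measured by $\Lambda$, the square $N$ has area $n$, horizontal sides of length $n_a$, and vertical sides of length $n_b$. Set
\begin{equation}
g=n-2-n_a-n_b\geq 1.
\end{equation}
By Pick's formula $N_\Lambda$ has $n+1+n_a+n_b\geq 8$ points, of which $g+3$ are interior.

Let $\cL$ be the space of polynomials with exponents in $N_\Lambda$ which vanish to order at least $3$ at $o$. Given an irreducible $F\in\cL$, let $X^\circ$ be the normalization of the curve $F=0$ in $\T$, and let $X$ be its smooth compactification. We call the points of $X-X^\circ$ {\it punctures\/}. The {\it marked points\/} are the punctures and the points over $o$.

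\begin{theorem}
\label{curve}
$\P\cL$ has dimension $2n-8-g$. It contains a dense Zariski open set $\cB$, defined over $\R$, with the following properties.
\begin{enumerate}
\item Each $F\in\cB$ is irreducible with Newton polygon $N$. Its only singularity in $\T$ is an ordinary triple point at $o$.
\item $X$ has genus $g$ and $2n_a+2n_b$ punctures.
\item The marked curves $X$ form a smooth family over $\cB$, whose monodromy is transitive on the three points $p_1,p_2,p_3$ over $o$.
\end{enumerate}
\end{theorem}

\subsection{The Tangent Cubic}

The {\it tangent cubic\/} of $F\in\cL$ is the cubic term of $F$ at $o$ in the coordinates $(\log x,\log y)$.

\begin{lemma}
\label{cubic}
The tangent cubics have no common root in $\C\P^1$.
\end{lemma}

\startproof
A polynomial $\sum c_{uv}x^uy^v$ lies in $\cL$ when $\sum c_{uv}q(u,v)=0$ for every polynomial $q$ of degree at most $2$. Its tangent cubic vanishes at $(\xi,\eta)$ when $\sum c_{uv}\ell(u,v)^3=0$, where $\ell=\xi u+\eta v$. So a common root gives a linear form $\ell\neq0$ such that $\ell^3$ agrees on $N_\Lambda$ with a polynomial of degree at most $2$. The set $N_\Lambda$ is symmetric about the center of $N$. Moving the origin to the center and taking odd parts, we get
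$$\ell^3=\ell' \quad\text{on } N_\Lambda$$
for some linear form $\ell'$.

Suppose that $\ell'$ is a multiple of $\ell$. Then the values of $\ell$ on $N_\Lambda$ lie in a set $\{0,\pm c\}$. Some value is repeated, so $\ell$ is proportional to $\det(\cdot,w)/n$ for a primitive $w=(w_1,w_2)\in\Lambda$. The latter form maps $\Lambda$ onto $\Z$, and the differences of points of $N_\Lambda$ generate $\Lambda$. Hence this form varies by at most $2$ on $N$. But it varies by $|w_1|+|w_2|\geq3$.

Suppose instead that $\ell$ and $\ell'$ are independent. If $m$ and $m\pm w$ lie in $N_\Lambda$, with $w\neq0$, then taking a second difference gives $\ell(m)\ell(w)^2=0$. If $\ell(w)=0$ then also $\ell'(w)=0$, which is impossible. So $\ell(m)=\ell'(m)=0$ and $m$ is the center. Now, two points of $N_\Lambda$ which are congruent mod $2\Lambda$ have their midpoint in $N_\Lambda$. Hence each of the four congruence classes contains at most two points of $N_\Lambda$. If some class contains two, then the center lies in $N_\Lambda$ and is alone in its class. So $N_\Lambda$ has at most $7$ points, a contradiction.
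\endproof

By Bertini's theorem, the generic tangent cubic has three distinct roots. Also, the pairs consisting of $F\in\cL$ and a root of its tangent cubic form a vector bundle over $\C\P^1$. This is an irreducible variety, so the monodromy is transitive on the roots.

\subsection{Special Curves}
\label{special}

Call $f=\alpha+\beta x+\gamma y+\delta xy$ {\it special\/} if
$$\alpha\beta\gamma\delta\neq0,\qquad \alpha\delta\neq\beta\gamma,$$
and $f$ vanishes at exactly three points of $\Gamma$. The curve $f=0$ is then the graph of a M\"obius transformation which preserves the unit circle. Put
\begin{equation}
\label{norm}
F_0(x,y)=\prod_{(\xi,\eta)\in\Gamma}f(\xi x,\eta y).
\end{equation}
Then $F_0\in\cL$ has Newton polygon $N$ and multiplicity exactly $3$ at $o$. The factors are pairwise non-proportional and $\Gamma$ permutes them transitively. Hence $F_0$ is irreducible on $\T$, and the curve $f=0$ is its normalization.

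\begin{lemma}
\label{sylvester}
A special polynomial exists.
\end{lemma}

\startproof
Use the coordinates $r=i(x+1)/(x-1)$ and $s=i(y+1)/(y-1)$. The points of $\Gamma$ with $x\neq1$ and $y\neq1$ become a finite set $\Sigma_0\subset\R^2$. A real line $s=\kappa r+c$ with $\kappa\neq0$ is a M\"obius graph. It contains $(x,y)=(1,1)$ and no other point with $x=1$ or $y=1$. Its four coefficients are $-c\pm i(1-\kappa)$ and $c\pm i(1+\kappa)$. So we need a line through exactly two points of $\Sigma_0$ which is not {\it forbidden\/}. The forbidden lines are the horizontal lines, the vertical lines, the lines $s=\pm r$, and the line at infinity.

We use Melchior's inequality \cite{MEL}: if a finite subset of $\R\P^2$ is not collinear, and $t_k$ lines contain exactly $k$ of its points, then
$$t_2\geq3+\sum_{k\geq4}(k-3)t_k.$$
The lines counted by $t_2$ are called {\it ordinary\/}.

By symmetry assume $n_a\geq n_b$. Form $\Sigma$ from $\Sigma_0$ by adding the vertical point at infinity if $n_a\geq2$, and the horizontal point at infinity if $n_b\geq2$. The choices $\zeta=\exp(\pm2\pi i/n)$ give two points of $\Sigma_0$ on a line $s=\kappa r$, and $\kappa\neq0,\pm1$ by Equation \ref{standing}. This line misses the added points. If nothing was added, then $r$ and $s$ take the same set of values on $\Sigma_0$, so again the line does not contain $\Sigma$. Thus $\Sigma$ is not collinear.

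The line $s=\pm r$ is ordinary only when $\gcd(a\mp b,n)=3$, and this cannot hold for both signs. There are $n/n_a-1$ values $x\neq1$ on $\Gamma$. Each gives a vertical line with $n_a$ points of $\Sigma_0$, except that $n_b-1$ of these lines have one point fewer. The same goes for horizontal lines, with $a$ and $b$ switched. Since $n_b\geq2$ forces $n_a\geq3$, no vertical line is ordinary.

If $n_b\neq2$, no horizontal line is ordinary either. Then at most two ordinary lines are forbidden, and we are done. If $n_b=2$, there are $n_a-1$ ordinary horizontal lines, so at most $n_a+1$ ordinary lines are forbidden. In this case $n/n_a$ is even and hence at least $4$. So at least two vertical lines contain $n_a+1$ points of $\Sigma$, and $t_2\geq2n_a-1>n_a+1$.
\endproof

\subsection{The Dimension Count}

Irreducibility is an open condition among polynomials with Newton polygon $N$. So, by the last two sections, the generic $F\in\cL$ is irreducible with Newton polygon $N$ and has an ordinary triple point at $o$. By generic smoothness, the marked curves form a smooth family over a dense Zariski open set $\cB$, which we can take invariant under conjugation. Say they have genus $g'$ and $m$ punctures.

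The closure of $F=0$ in the toric surface of $N$ has arithmetic genus $g+3$. Hence $g'\leq g$, and equality means that $o$ is the only singularity. Each side of $N$ contributes at least one puncture and at most its length. Hence $4\leq m\leq2n_a+2n_b$.

We get the reverse inequalities by a deformation argument of the kind used by Zariski \cite{ZAR}. Given a tangent vector $\dot F$ to $\cB$, trivialize the family near a point of $X$ and form
$$\omega=\frac{\dot x}{x}\,\frac{dy}{y}-\frac{\dot y}{y}\,\frac{dx}{x}.$$
A change of trivialization adds a tangent vector to $(\dot x,\dot y)$ and does not change $\omega$. So $\omega$ is a global form, holomorphic on $X^\circ$. Using trivializations which fix the marked points, we see that $\omega$ has at most simple poles at the punctures and vanishes at $p_1,p_2,p_3$. If $\omega=0$ then $\dot F$ vanishes on the curve, so $\dot F$ is a constant multiple of $F$. Thus the tangent space of $\cB$ injects into the space of such forms. Since $m>3$, Riemann--Roch gives
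$$\dim\cB\leq g'+m-4.$$
On the other hand, a triple point is $6$ linear conditions, so
$$\dim\cB\geq n+n_a+n_b-6=g+(2n_a+2n_b)-4.$$
Hence equality holds everywhere. This proves Theorem \ref{curve}.

\newpage

\section{The Triangle}

\subsection{Goal of the Chapter}

In this chapter we build orbits of $T$ from curves and divisors, and then show that almost every orbit arises in this way.

The map $(u,v)\mapsto P_{ua+vb}$ is a $\Lambda$-periodic net of quadrilaterals, and $T$ is its Laplace transformation in the sense of Doliwa \cite{DOL}. The functions $\psi$ below are the Baker--Akhiezer functions of this theory, due to Krichever \cite{KR} and Oblomkov--Penskoi \cite{OP}. See \cite{GK}, \cite{FOCK}, \cite{AGR} for the dimer viewpoint and \cite{SOL} for the pentagram map. We give the proofs because we need the polygons themselves and not just their projective classes.

\subsection{From Divisors to Orbits}

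Fix $F\in\cB$. By Theorem \ref{curve}, each side of $N$ contributes the maximum number of punctures. So there are punctures $Q_j$ and $Q'_j$, for $j\in\Z/n_a$, at which $x^uy^v$ has orders $v/n_a$ and $-v/n_a$. There are also punctures $R_j$ and $R'_j$, for $j\in\Z/n_b$, at which it has orders $u/n_b$ and $-u/n_b$. We label each family of punctures, and the three points $p_j$, in any order.

Define divisors $Q(m)$ for $m\in\Z$ by $Q(0)=0$ and $Q(m+1)=Q(m)+Q_m$. Define $Q'(m)$, $R(m)$, $R'(m)$ in the same way. Let
\begin{equation}
d(u,v,t)=R'(u+t)-R(u)+Q'(v)-Q(v+t).
\end{equation}
This divisor has degree $0$. Adding $(u',v')\in\Lambda$ to $(u,v)$ subtracts $\Div(x^{u'}y^{v'})$ from it. Also
\begin{equation}
\label{shift}
d(u,v,t+n)=d(u,v,t)+V,\qquad V=\frac n{n_b}\sum_jR'_j-\frac n{n_a}\sum_jQ_j.
\end{equation}

As usual, $L(D)$ is the space of meromorphic functions with divisor at least $-D$. Call an effective divisor $D$ of degree $g$ {\it generic\/} if
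\begin{itemize}
\item $D$ contains no marked point;
\item $L(D+C)=0$ for each divisor $C$ of degree $-1$ on the marked points;
\item each linear system $|D+R'_j|$ has no base points.
\end{itemize}
This excludes countably many proper subvarieties. (For the last item, a base point $q$ makes $D+R'_j-q$ a special divisor of degree $g$, and the classes of these depend on $g-2$ parameters.) If $D$ is generic and $C$ is a divisor of degree at least $-1$ on the marked points, then $\dim L(D+C)=\deg C+1$.

Let $\psi_{u,v,t}$ span $L(D+d(u,v,t))$. It does not vanish at any $p_j$. Define
\begin{equation}
\label{orbit}
P^t_{ua+vb}(F,D)=[\psi_{u,v,t}(p_1):\psi_{u,v,t}(p_2):\psi_{u,v,t}(p_3)].
\end{equation}
This makes sense because every character of $\T$ equals $1$ at each $p_j$.

\begin{lemma}
\label{laplace}
In each of these polygons, no three of the vertices with indices $i$, $i+a$, $i+b$, $i+a+b$ are collinear. Moreover $T(P^t(F,D))=P^{t+1}(F,D)$.
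\end{lemma}

\startproof
Let $i=ua+vb$. Abbreviate $R=R_u$, $R'=R'_{u+t}$, $Q=Q_{v+t}$, $Q'=Q'_v$, and put
\begin{equation}
\label{bigM}
M=D+d(u,v,t)+R'+Q'.
\end{equation}
Since $D$ is generic, evaluation at $p_1,p_2,p_3$ is an isomorphism $L(M)\to\C^3$. For $q\in\{R,R',Q,Q'\}$, the subspace $L(M-q)$ gives a line $\ell_q$ in $\C\P^2$. By genericity again, no three of these four lines are concurrent. Comparing divisors, we get
$$P^t_i=\ell_{R'}\cap\ell_{Q'},\quad P^t_{i+a}=\ell_R\cap\ell_{Q'},\quad
P^t_{i+b}=\ell_{R'}\cap\ell_Q,\quad P^t_{i+a+b}=\ell_R\cap\ell_Q.$$
This gives the first claim. It also shows that $T(P^t)_i=\ell_Q\cap\ell_{Q'}$. The second claim follows because $M-Q-Q'=D+d(u,v,t+1)$.
\endproof

\subsection{From Polygons to Divisors}

Suppose that $P=A(P^0(F,D))$ for a projective transformation $A$. The {\it triangle\/} $E_1,E_2,E_3$ of $P$ is the image under $A$ of the three basis points.

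\begin{lemma}
\label{recover}
$P$ determines $F$, $D$, and the point $E_j$ attached to each $p_j$, by a recipe which commutes with complex conjugation.
\end{lemma}

\startproof
Lift the vertices to vectors $\widehat P_i\in\C^3$. There are relations
$$\alpha_i\widehat P_i+\beta_i\widehat P_{i+a}+\gamma_i\widehat P_{i+b}+\delta_i\widehat P_{i+a+b}=0,$$
unique up to scale, with all coefficients nonzero. Define an $n\times n$ matrix $K(x,y)$ by
\begin{equation}
(K\phi)_i=\alpha_i\phi_i+x\beta_i\phi_{i+a}+y\gamma_i\phi_{i+b}+xy\delta_i\phi_{i+a+b}.
\end{equation}
Other choices only rescale the rows and columns. The polynomial $\det K$ has exponents in $N_\Lambda$, and its constant term $\prod\alpha_i$ is nonzero.

Scale the functions $\psi_{u,v,0}$ so that a shift by $(u',v')\in\Lambda$ multiplies them by $x^{u'}y^{v'}$, and take the lifts given by Equation \ref{orbit}. Since $L(M)\to\C^3$ is injective, the functions satisfy the same relations as the lifts. So the vector
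$$\phi_{ua+vb}=x^{-u}y^{-v}\psi_{u,v,0}$$
lies in the kernel of $K$ along the curve. Hence $F$ divides $\det K$. Comparing Newton polygons, we see that $\det K$ is a constant multiple of $F$.

At a smooth point of the curve the kernel is one-dimensional. So $P$ determines $\phi$ up to scale. Since $\psi_{0,0,0}$ is constant and $|D+R'_0|$ has no base points, $D$ is the polar divisor of $x\phi_a/\phi_0$ on $X^\circ$. Finally, the value of $\phi$ at $p_j$ is the list $Z_j(\widehat P_i)$. This determines the linear form $Z_j$ up to scale, and the three forms determine the triangle.
\endproof

In particular, $E_j$ is a rational function of $P$ and of one root of the tangent cubic of $\det K$.

Let $\cS$ be the space of pairs $(F,D)$ with $F\in\cB$ and $D$ effective of degree $g$. It is a smooth irreducible variety of dimension $2n-8$, defined over $\R$.

\begin{theorem}
\label{spectral}
There is a dense Zariski open set $\cU$ of polygons, invariant under conjugation and projective transformations, and an algebraic submersion $P\mapsto(F,D)$ from $\cU$ to $\cS$, defined over $\R$, with the following property. Whenever $D$ is generic, we have $P^t=A(P^t(F,D))$ for all $t$, for some labeling of the marked points and some projective transformation $A$.
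\end{theorem}

\startproof
The quadruples $(F,D,\text{labeling},A)$ form a variety of pure dimension $2n$. The construction of $P^0(F,D)$ and the proof of Lemma \ref{recover} use only finitely many of the genericity conditions. These define a dense Zariski open set of quadruples, on which $A(P^0(F,D))$ is a morphism to $(\C\P^2)^n$. The polygon determines $(F,D)$. It contains four points in general position, so together with the labeling it determines $A$. Thus the morphism has finite fibers, and it is dominant on each component.

The recipe of Lemma \ref{recover} therefore gives a rational map from $(\C\P^2)^n$ to $\cS$. Its general fiber has dimension $8$, so it is dominant, and hence a submersion on a dense Zariski open set. We can take this set inside the image of our morphism, and invariant as required. The last claim follows from Lemma \ref{laplace}.
\endproof

The submersion restricts to a submersion $\cU(\R)\to\cS(\R)$, and submersions pull back null sets to null sets. So it suffices to prove Theorem \ref{main} for the orbits in Equation \ref{orbit}, for almost every complex pair $(F,D)$ and almost every real pair. In the real case, conjugation acts on $X$, and it permutes the $p_j$ just as it permutes the $E_j$.

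\newpage

\section{The Exponents}

\subsection{Goal of the Chapter}

Let $F\in\cB$. Let $\Omega$ be the unique meromorphic form on $X$ which has imaginary periods, simple poles of residue $1/n_a$ at the $Q_j$ and $-1/n_b$ at the $R'_j$, and no other poles. The residue divisor of $n\Omega$ is $-V$. Let $h=\operatorname{Re}\int\Omega$. Up to a constant, $h$ is the only harmonic function on $X^\circ$ for which
\begin{equation}
\label{growth}
h-\log^+|x|+\log^+|1/y|\quad\text{is bounded.}
\end{equation}
The {\it exponents\/} are
\begin{equation}
\lambda_j=h(p_j).
\end{equation}
Only their differences matter. The normalization of $\Omega$ is a real linear system in the periods, so these differences are locally real analytic functions of $F$.

We will show that the exponents govern the orbit, and that they are almost always distinct over $\C$.

\subsection{The Drift}

Let $\Theta\subset\Pic^{g-1}(X)$ be the theta divisor, which consists of the effective classes. Call a generic divisor $D$ {\it tame\/} if for each divisor $C$ of degree $-1$ on the marked points there is a constant $c$ such that
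$$\dist(D+C+mV,\ \Theta)\geq(2+|m|)^{-c}\qquad\text{for all } m\in\Z.$$

\begin{lemma}
\label{tame}
For each $F\in\cB$, almost every $D$ is tame. For each real $F\in\cB$, almost every real $D$ is tame.
\end{lemma}

\startproof
The map from effective divisors of degree $g$ to $\Pic^g(X)$ is birational, so we may work with classes. Let $J$ be $\Pic^g(X)$ in the complex case, and the fixed set of conjugation in $\Pic^g(X)$ in the real case. The latter is a finite union of totally real tori of dimension $g$. In the real case $V$ is a real divisor. So in both cases translation by $V$ preserves $J$ and its Haar measure.

The hypersurface $\Theta-C$ is locally the zero set of a holomorphic function, which does not vanish on any open subset of $J$. On a compact set, a nonzero real analytic function is smaller than $\epsilon$ in modulus only on a set of measure $O(\epsilon^{c'})$, for some $c'>0$. So the points of $J$ within $\epsilon$ of $\Theta-C-mV$ have measure $O(\epsilon^{c'})$, uniformly in $m$. Take $\epsilon=|m|^{-2/c'}$. By the Borel--Cantelli Lemma, almost every $D$ satisfies the desired bound for large $|m|$. Genericity handles the remaining $m$.
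\endproof

\begin{lemma}
\label{drift}
Let $D$ be tame. Let $C$ be a divisor of degree $0$ on the marked points which does not involve $p_j$ or $p_k$. Let $\psi_m$ span $L(D+C+mV)$. Then
$$\log|\psi_m(p_j)/\psi_m(p_k)|=mn(\lambda_j-\lambda_k)+O(\log|m|).$$
\end{lemma}

\startproof
Let $\mathbf g(p,q)$ be a Green function of $X$, normalized so that $\mathbf g(p,q)-\log\dist(p,q)$ is bounded. Extend it linearly to divisors in the second variable. Up to constants independent of $p$, we have
$$\log|\psi_m(p)|=\mathbf g(p,\Div\psi_m),\qquad nh(p)=-\mathbf g(p,V).$$
Write $\Div\psi_m=D_m-D-C-mV$, with $D_m$ effective of degree $g$. Then
$$\log|\psi_m(p_j)/\psi_m(p_k)|=mn(\lambda_j-\lambda_k)+\mathbf g(p_j,D_m)-\mathbf g(p_k,D_m)+O(1).$$
If $q$ is a point of $D_m$, then $D+C-p_j+mV$ is equivalent to $(D_m-q)+(q-p_j)$. This class is within $O(\dist(q,p_j))$ of $\Theta$. By tameness, $\dist(q,p_j)$ is at least a fixed negative power of $|m|$ when $|m|$ is large. So $\mathbf g(p_j,D_m)=O(\log|m|)$, and likewise for $p_k$.
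\endproof

Now we prove Statement 1 of Theorem \ref{main}. Write $t=t_0+mn$ with $0\leq t_0<n$. For the vertices, apply Lemma \ref{drift} with $C=d(u,v,t_0)$. The two diagonals are the lines $\ell_q$ from Lemma \ref{laplace}, for $q=Q'$ and $q=R'$. Let $l$ be the third index, and let $\psi$ span $L(M-q-p_l)$. Then $\psi$ gives a point of $\ell_q$, so the coordinates of this line satisfy
$$Z_j^*\psi(p_j)+Z_k^*\psi(p_k)=0.$$
Increasing $t$ by $n$ adds $V$ to $M$ and does not change $q$. So Lemma \ref{drift} applies to $\psi$ and gives the estimate for the lines.

\subsection{The Degeneration}

Let $f$ be special and let $F_0$ be as in Equation \ref{norm}. On the curve $f=0$, the harmonic function
$$h_0=\log|\alpha+\beta x|$$
satisfies Equation \ref{growth}. It takes each value at most twice on the circle $|x|=1$. So {\it its values on the three branches of $F_0$ at $o$ are not all equal\/}. On this circle we also have
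\begin{equation}
\label{slope}
\left|\frac{d\log y}{d\log x}\right|=\frac{|\alpha\delta-\beta\gamma|}{|\alpha+\beta x|^2}.
\end{equation}
So two branches at $o$ with the same tangent have the same value of $h_0$.

\begin{lemma}
\label{degen}
Let $F_m\in\cB$ converge to $F_0$. After adding constants, the functions $h_m$ converge to $h_0$, locally uniformly along the smooth part of $F_0=0$. If the tangent of $F_m$ at $p_j$ converges to the tangent of some branch of $F_0$ at $o$, then $h_m(p_j)$ converges to the value of $h_0$ on that branch.
\end{lemma}

\startproof
Blow up $o$. All our curves have multiplicity exactly $3$ there, so the strict transforms $X_m^\circ$ converge to the strict transform $X_0^\circ$. The smooth part of $X_0^\circ$ is a sphere with finitely many points removed. Take $\rho$ large and set
$$u_m=h_m-\log^+|x/\rho|+\log^+|1/(\rho y)|.$$
The function $u_m$ is continuous on the compact curve $X_m$, and harmonic except where $|x|=\rho$ or $|y|=1/\rho$. So it takes its extreme values on these level sets. The level sets converge to two circles in the smooth part of $X_0^\circ$.

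Normalize so that $\min u_m=0$, and let $c_m=\max u_m$. Suppose $c_m\to\infty$ along a subsequence. The functions $h_m/c_m$ are harmonic and locally uniformly bounded, so a further subsequence converges on the smooth part of $X_0^\circ$. The limit is harmonic with values in $[0,1]$, and hence constant. But it takes both values $0$ and $1$ on the two circles. This contradiction shows that $c_m$ is bounded. Hence the $h_m$ are locally uniformly bounded, and each of their subsequential limits differs from $h_0$ by a bounded harmonic function, that is, by a constant. This proves the first claim.

The points $p_j$ converge to a point $q$ of $X_0^\circ$ on the exceptional curve. By Equation \ref{slope}, $h_0$ has the same value $h_0(q)$ on all the branches through $q$. On the boundary of a small ball about $q$, the function $h_m$ is close to $h_0(q)$ for large $m$. The maximum principle gives the second claim.
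\endproof

\begin{corollary}
\label{distinct}
For almost every complex $F\in\cB$ the exponents are distinct.
\end{corollary}

\startproof
The differences $\lambda_j-\lambda_k$ are real analytic on the universal cover of $\cB$, which is connected. The monodromy contains a $3$-cycle of the $p_j$. So if one difference vanishes identically, they all do. By Lemmas \ref{sylvester} and \ref{degen}, they do not all vanish near $F_0$.
\endproof

This completes the proof of Theorem \ref{main} for complex polygons.

\subsection{Glick's Operator}

\begin{lemma}
\label{glick}
Let $G_P$ be a $3\times3$ matrix which depends rationally on $P$. Suppose that $G_{T(P)}=G_P$ and $G_{A(P)}=AG_PA^{-1}$ for all projective transformations $A$. Then $E_1,E_2,E_3$ are eigenvectors of $G_P$.
\end{lemma}

\startproof
It suffices to treat $P=P^0(F,D)$ for almost every complex $(F,D)$. Let $\psi_m=\psi_{0,0,mn}$, and let $D_m=D+mV+\Div\psi_m$. The function $\psi_{u,v,mn}/\psi_m$ spans $L(D_m+d(u,v,0))$. Hence
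$$P^{mn}=A_m(P^0(F,D_m)),\qquad A_m=\operatorname{diag}(\psi_m(p_1),\psi_m(p_2),\psi_m(p_3)).$$
There are sequences $m\to+\infty$ and $m\to-\infty$ along which $mV\to0$ in the Jacobian. Along these $D_m\to D$, so the matrices $A_m^{-1}G_PA_m=G_{P^0(F,D_m)}$ are bounded. By Lemma \ref{drift} and Corollary \ref{distinct}, a nonzero off-diagonal entry would blow up along one of the two sequences.
\endproof

This applies to Glick's operator \cite{GLICK}, and to the operators in \cite[\S 9.2]{SCH2} for $n=3k+1$ and $n=3k+2$.

\newpage

\section{The Real Polygons}

\subsection{Goal of the Chapter}

Corollary \ref{distinct} says nothing about real curves, because a nonzero real analytic function on $\cB$ can vanish on a whole component of $\cB(\R)$. This really happens: for real $F$ the function $h$ is invariant under conjugation, so $\lambda_j=\lambda_k$ whenever $p_k=\overline p_j$. We must show that there are no other coincidences.

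By a {\it chain\/} we mean an element of $H_1(X^\circ,\{p_1,p_2,p_3\};\Z)$. Call $F$ {\it non-resonant\/} if
$$\int_\sigma\Omega\notin2\pi i\Q\qquad\text{for every chain $\sigma$ with }\partial\sigma\neq0.$$

\begin{theorem}
\label{nonres}
Almost every $F\in\cB(\R)$ is non-resonant.
\end{theorem}

This gives Statement 2 of Theorem \ref{main}. Indeed, for real $F$ and any chain $\sigma$, the integrals of $\Omega$ over $\sigma$ and $\overline\sigma$ are conjugate. So
\begin{equation}
\label{conj}
\int_{\sigma+\overline\sigma}\Omega=2h(\partial\sigma).
\end{equation}
If $\lambda_j=\lambda_k$ and $\sigma$ runs from $p_k$ to $p_j$, this integral is $0$. Non-resonance then gives $p_j+\overline p_j=p_k+\overline p_k$, which means that $p_k=\overline p_j$.

\subsection{The Monodromy}

We use some mixed Hodge theory, for which \cite{PS} is a general reference. Let $H$ be the subspace of $H^1(X^\circ,\{p_1,p_2,p_3\};\Q)$ consisting of the classes whose values on small loops around the punctures are proportional to the residues of $\Omega$. For $\xi\in H_\C$, let $\res(\xi)$ be the number such that $\xi-\res(\xi)\Omega$ vanishes on these loops. The spaces $H$ form a local system on $\cB$ with an invariant lattice, and $\res$ is a flat functional.

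The space $H$ carries a mixed Hodge structure with weights $0,1,2$. Here $W_1=\ker(\res)$, and $W_0$ consists of the classes which vanish on closed chains. We identify $W_0$ with the functions on $\{p_1,p_2,p_3\}$ modulo constants. The nontrivial step of the Hodge filtration is the space $\cF$ spanned by $\Omega$ and the holomorphic forms on $X$. It has dimension $g+1$ and depends holomorphically on $F$.

The vector $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ is an element of $W_0\otimes\R$. Since $\operatorname{Re}\Omega=dh$, we have
\begin{equation}
\label{height}
\Omega+\overline\Omega=2\lambda\quad\text{in }H_\C.
\end{equation}
In the language of \cite{HAIN}, the numbers $\lambda_j-\lambda_k$ are heights of biextensions. We need two standard facts.

\begin{enumerate}
\item Each mixed Hodge structure has a Deligne splitting $\bigoplus I^{p,q}$. It is compatible with morphisms, duals and tensor products \cite{PS}.
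\item (Theorem of the Fixed Part \cite{SZ}; see also \cite{AND}.) In an admissible variation of mixed Hodge structure over a smooth connected variety, the monodromy invariants form a mixed Hodge substructure of each fiber, and this structure does not depend on the fiber. Variations of geometric origin are admissible. This includes $H$, its tensor constructions, and their pullbacks to finite covers.
\end{enumerate}

For $H$, the summands $I^{0,0}$, $I^{1,0}$, $I^{0,1}$ are $W_0\otimes\C$, the holomorphic forms, and the antiholomorphic forms. The last summand is $I^{1,1}=\cF\cap(\overline\cF+W_0\otimes\C)$, and this equals $\C\Omega$ by Equation \ref{height}.

Let $\mathbf M\subset GL(H)$ be the Zariski closure of the monodromy group. For $w\in W_0\otimes\C$ define the operator $\nu_w(\xi)=\res(\xi)w$. The proof of the next result follows the pattern of Andr\'e's normality theorem \cite{AND}.

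\begin{lemma}
\label{center}
$1+\nu_w\in\mathbf M(\C)$ for every $w\in W_0\otimes\C$.
\end{lemma}

\startproof
Trivialize $H$ over the universal cover of $\cB$. Let $Y_F$ be the operator which acts by $p+q$ on $I^{p,q}$. It agrees with its conjugate $\overline Y_F$ on $W_1$. By Equation \ref{height},
$$(Y_F-\overline Y_F)\Omega=2\Omega-\overline Y_F(2\lambda-\overline\Omega)=2\Omega+2\overline\Omega=4\lambda.$$
Hence $Y_F-\overline Y_F=4\nu_{\lambda(F)}$.

By Chevalley's theorem, $\mathbf M$ is the stabilizer of a line $\Q\tau$ in some tensor construction on $H$. The monodromy preserves a lattice, so it acts on $\tau$ by signs. Thus $\tau$ is invariant on a cover of degree at most $2$. Let operators act on tensors as derivations. By the two facts above, $Y_F\tau$ does not depend on $F$. Since $\tau$ is real, neither does $\overline Y_F\tau$. Hence
$$\nu_{\lambda(F)-\lambda(F')}\tau=0$$
for all $F,F'$ in the universal cover.

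By Corollary \ref{distinct} we can choose $F$ with $\lambda(F)\neq0$. By Theorem \ref{curve}, both cyclic permutations of $\lambda(F)$ occur as $\lambda(F')$. The two resulting differences span $W_0\otimes\C$. So every $\nu_w$ kills $\tau$, and $\exp(\nu_w)=1+\nu_w$ fixes $\tau$.
\endproof

\subsection{The Proof of Non-Resonance}

Let $B$ be a small ball in $\cB(\R)$ and let $\sigma_0$ be a chain with $\partial\sigma_0\neq0$. The integral of $\Omega$ over $\sigma_0$ is real analytic on $B$. There are countably many chains and countably many forbidden values. So it suffices to show that this integral is not constant. Suppose that it equals $c$ throughout $B$.

Conjugation reverses the intersection form on $H_1(X;\Q)$, so its invariant subspace is Lagrangian. Choose closed chains $\sigma_1,\dots,\sigma_g$, each of the form $\sigma+\overline\sigma$ with $\sigma$ closed, which give a basis of this subspace. By Equation \ref{conj}, $\Omega$ has zero periods on them throughout $B$. By Riemann's bilinear relations, $\det(\int_{\sigma_i}\omega_j)\neq0$ for a basis $\omega_1,\dots,\omega_g$ of holomorphic forms.

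Consider the $g+1$ flat functionals
$$\ell_0=\int_{\sigma_0}-\ c\cdot\res,\qquad \ell_i=\int_{\sigma_i}\quad(i=1,\dots,g).$$
They all kill $\Omega$ when $F\in B$. So their determinant on $\cF$ vanishes on $B$. This determinant is holomorphic in $F$, and $B$ is a totally real submanifold of maximal dimension. So it vanishes on the whole universal cover of $\cB$.

Now fix $F\in B$. We have shown that the determinant vanishes on $\mu(\cF)$ for each monodromy element $\mu$. This is an algebraic condition on $\mu$, so it holds for all $\mu\in\mathbf M(\C)$. By Lemma \ref{center} we can take $\mu=1+\nu_w$ with $w(\partial\sigma_0)\neq0$. Then $\mu(\cF)$ has the basis $\Omega+w,\omega_1,\dots,\omega_g$, and the determinant is
$$w(\partial\sigma_0)\cdot\det\Big(\int_{\sigma_i}\omega_j\Big)\neq0.$$
This contradiction proves Theorem \ref{nonres}.

\subsection{Equidistribution}

It remains to prove Statement 3 of Theorem \ref{main}. Suppose that $F$ is real and non-resonant, $D$ is generic, and $p_2=\overline p_1$. Fix $u,v,t_0$, and let
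$$D'=D+d(u,v,t_0),\qquad \psi_m=\psi_{u,v,t_0+mn}.$$
The numbers $Z_1/Z_2$ we want to study lie on the unit circle, and they are a fixed multiple of $\psi_m(p_1)/\psi_m(p_2)$. So it suffices to show that these ratios have a limiting distribution which is invariant under rotation.

Let $\mathcal T$ be the torus of unitary characters of $H_1(X,\{p_1,p_2\};\Z)$. The form $n\Omega$ has integer residues and imaginary periods, and $\lambda_1=\lambda_2$. Hence
$$\chi(\sigma)=\exp\Big(n\int_\sigma\Omega\Big)$$
defines an element $\chi\in\mathcal T$. Let $\mathcal K$ be the closure of the group it generates. By non-resonance, every $\sigma$ with $\chi(\sigma)=1$ is closed. By Pontryagin duality, $\mathcal K$ contains the circle $U$ of characters which are trivial on closed chains.

Fix a path $\sigma_0$ from $p_2$ to $p_1$. Given $\kappa\in\mathcal T$, let $\phi_\kappa$ be a nonzero multivalued meromorphic function on $X$, with divisor at least $-D'$, which is multiplied by $\kappa(\sigma)^{-1}$ on going around a loop $\sigma$. It is a section of a line bundle of degree $g$ which depends real analytically on $\kappa$. Define
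$$\rho(\kappa)=\kappa(\sigma_0)\,\phi_\kappa(p_1)/\phi_\kappa(p_2),$$
where the two values are compared along $\sigma_0$. This is well defined and continuous outside the real analytic set $\mathcal N$ where the line bundle lies in $\Theta+p_1$ or $\Theta+p_2$. For $\kappa'\in U$ we have $\rho(\kappa'\kappa)=\kappa'(\sigma_0)\rho(\kappa)$.

When $\kappa=\chi^m$, the bundle is that of $D'+mV$, and we can take $\phi_\kappa=\psi_m\exp(-mn\int\Omega)$. So $\chi^m\notin\mathcal N$ and
$$\rho(\chi^m)=\psi_m(p_1)/\psi_m(p_2).$$
Each component of $\mathcal K$ contains a power of $\chi$, so $\mathcal N\cap\mathcal K$ is a closed null set in $\mathcal K$. By Weyl's theorem the powers $\chi^m$ equidistribute in $\mathcal K$, in either direction. So our ratios are distributed according to the image of Haar measure under $\rho$. Since $U\subset\mathcal K$, this image is invariant under rotation. The proof of Theorem \ref{main} is complete.

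\newpage

\section{The Exceptions}

\subsection{Goal of the Chapter}

We now prove Theorem \ref{sharp}. Thus $(a,b)=(2,1)$ and $n\geq7$.

Here $\Gamma$ lies on the curve $x=y^2$. Given three distinct $n$th roots of unity $y_1,y_2,y_3$, define $f=\alpha+\beta x+\gamma y+\delta xy$ by
\begin{equation}
\label{three}
f(y^2,y)=(y-y_1)(y-y_2)(y-y_3).
\end{equation}
Then $|\alpha|=\delta=1$ and $|\beta|=|\gamma|=|y_1+y_2+y_3|$. Also
$$\alpha\delta-\beta\gamma=(y_1+y_2)(y_2+y_3)(y_3+y_1).$$
So $f$ is special provided that $y_1+y_2+y_3\neq0$ and no two of the roots are opposite. The first statement of Theorem \ref{sharp} comes from isosceles triples and the second from a scalene triple.

\subsection{The Three Real Types}

Take the triple $1,e^{i\vartheta},e^{-i\vartheta}$. Then $F_0$ is real, and a short calculation gives
$$h_0|_{y=e^{\pm i\vartheta}}-h_0|_{y=1}=\log\left|\frac{\cos\vartheta}{\cos(\vartheta/2)}\right|.$$
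This is negative for $\vartheta=2\pi/n$. It is positive for $\vartheta=2\pi j/n$ with $n/3<j<n/2$, and such a $j$ exists because $n\geq7$. In both cases $f$ is special. The slopes of the three branches at $o$ are real, so the two conjugate branches are tangent. By Equation \ref{slope} the third branch is not tangent to them. Thus the tangent cubic of $F_0$ has a real double root and a simple root.

\begin{lemma}
\label{perturb}
Arbitrarily close to $F_0$ there are real $F\in\cB$ whose punctures are all real, and for which the double root splits as we please, either into two real roots or into a conjugate pair.
\end{lemma}

\startproof
The conditions we impose are open, so we need not check that $F\in\cB$. If $n$ is odd, each side of $N$ has one puncture, and it is real. By Lemma \ref{cubic} there is a real $F_1\in\cL$ whose tangent cubic does not vanish at the double root. The polynomials $F_0\pm\epsilon F_1$ give the two splittings.

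Suppose $n=2k$. Each vertical side has one puncture. The punctures on a horizontal side correspond to the roots of a quadratic polynomial in $x^k$. For $F_0$ this polynomial has a nonzero double root. Let $z=x/y^2$, and consider
$$F_1=x^k(1-1/z)^3,\quad F_2=x^ky^n(1-z)^3,\quad F_3=xy^{n-2}(1-z)^2(1-x^k).$$
Since $k\geq4$, these belong to $\cL$. Their only exponents on $\partial N$ are the midpoint of the bottom side, for $F_1$, and the midpoint of the top side, for $F_2$. The branches of $F_0$ at $o$ are transverse to $x=1$. They are also transverse to $z=1$, because the roots in Equation \ref{three} are simple. So the tangent cubic of $F_3$ does not vanish at the double root.

Now take $F_0+\epsilon(\pm F_1\pm F_2+cF_3)$ with $\epsilon>0$ small. Choose the signs so that both quadratic polynomials have distinct real roots. For $|c|$ large, the sign of $c$ decides the splitting.
\endproof

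Take such an $F$ and a real generic $D$. All the divisors $d(u,v,t)$ are real, so we can arrange that $\psi_{u,v,t}(\overline p)=\overline{\psi_{u,v,t}(p)}$. Then the vertices in Equation \ref{orbit} lie in a real form of $\C\P^2$, and some $A$ takes them to a real polygon $P$. By the proof of Theorem \ref{spectral}, $P\in\cU$ unless $(F,D)$ lies in a proper subvariety of $\cS$. We avoid this by a small real perturbation.

If the three roots of the tangent cubic are real, then almost every real polygon near $P$ has Type I. If two roots are conjugate, Lemma \ref{degen} tells us the order of the exponents, and this order persists near $P$. The first choice of $\vartheta$ gives Type II and the second gives Type III. This proves Statement 1 of Theorem \ref{sharp}.

\subsection{Complex Orbits That Do Not Collapse}

\begin{lemma}
\label{torsion}
There is no $k\geq1$ such that $kV$ is principal for all $F\in\cB$.
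\end{lemma}

\startproof
Take the triple $1,\zeta,\zeta^3$, where $\zeta=e^{2\pi i/n}$. Since $n\geq7$, it gives a special $f$. The curve $f=0$ is preserved by the involution
$$\iota(x,y)=\Big(\frac{\alpha\gamma}{\beta\delta x},\ \frac{\alpha\beta}{\gamma\delta y}\Big),$$
which descends to $\T$. If $\iota(o)=o$, then a reflection of the circle preserves our triple. This is impossible, because the triple is scalene. So $o'=\iota(o)$ is a second triple point of $F_0$. We have $h_0\circ\iota=h_0-\log|xy|+\text{const}$. So the values of $h_0$ on the three branches at $o'$ are not all equal.

Suppose that $kV$ is always principal, and let $F_m\in\cB$ converge to $F_0$. There are holomorphic functions $\phi_m$ on $X_m^\circ$ with $\log|\phi_m|=knh_m$. By Lemma \ref{degen} we can scale them to converge to $(\alpha+\beta x)^{kn}$ along the smooth part of $F_0=0$. This limit takes at least two different values on the branches at $o'$. Surround these values by small disjoint closed disks.

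Let $Y_m$ be the part of $X_m^\circ$ in a small ball about $o'$. For large $m$ it is a Milnor fiber of a reduced plane curve singularity, so it is connected. The set $\phi_m(\partial Y_m)$ lies in the union of the disks and meets each of them. The set $\phi_m(Y_m)$ is bounded, and by the open mapping theorem its frontier lies in the disks. So it lies in the union of the disks. This contradicts connectedness.
\endproof

\begin{lemma}
\label{hit}
Every open subset of $\cS$, with the $p_j$ labeled, contains pairs $(F,D)$ such that
$$D+mV-p_1\in\Theta,\qquad D+mV-p_2\notin\Theta,$$
with $m$ as large as we like.
\end{lemma}

\startproof
Locally on $\cB$, write the Jacobian as $\C^g/(\Z^g+\tau\Z^g)$, and write $V=r+\tau r'$ with $r,r'\in\R^g$. These vectors are real analytic in $F$. Suppose they are constant on an open set. Then they are locally constant everywhere, and they give a point of $H_1(X;\R/\Z)$ which is fixed by the monodromy. The total space of our family of curves is birational to a projective bundle over $\T$, so it is rational. By the global invariant cycle theorem \cite{DEL}, the monodromy fixes no nonzero class in $H^1(X;\R)$. So its fixed subgroup in $H_1(X;\R/\Z)$ is finite. This contradicts Lemma \ref{torsion}.

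Hence we can find a holomorphic arc $(F(s),D(s))$ in the given open set with
$$V(s)=r+\tau(s)r'+sw+O(s^2),\qquad w\neq0,$$
where now $r,r'$ are constant. The set $(\Theta+p_1)\cap(\Theta+p_2)$ has codimension $2$. So we can choose $D=D(0)$ outside $\Theta+p_1$ in such a way that the complex line $D+\C w$ misses this set.

The line does meet $\Theta+p_1$. This is a case of a theorem of Ax \cite{AX}, and here is a short proof. Let $\theta$ be the theta function of this divisor, and let $\|\theta\|$ be its usual norm, a continuous function on the compact torus. On the line, $\theta$ is entire of order at most $2$. If it has no zeros, then $\log\|\theta\|$ is a real quadratic polynomial with negative Laplacian. So $\|\theta\|\to0$ along some ray from $D$. But the ray keeps returning close to $D$, where $\|\theta\|>0$.

Let $m\to\infty$ along a sequence for which $mr$ and $mr'$ tend to $0$ mod $\Z^g$. Then
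$$D(z/m)+mV(z/m)\longrightarrow D+zw$$
locally uniformly in $z\in\C$. Suppose $D+z_0w\in\Theta+p_1$. By Hurwitz's theorem, for large $m$ the left side lies in $\Theta+p_1$ at some point $z_m$, with $z_m\to z_0$. It does not lie in $\Theta+p_2$ there, because $D+z_0w$ does not. Take $s=z_m/m$.
\endproof

Now we prove Statement 2 of Theorem \ref{sharp}. The polygons with distinct exponents form a dense open set. So it suffices to work in a small open set $\mathcal V\subset\cU$ on which $\lambda_1>\lambda_2>\lambda_3$ and the distance from $E_1$ to the line $E_2E_3$ exceeds some $3\epsilon>0$.

Let $O_k\subset\mathcal V$ be the set of polygons for which there is some $t\geq k$ such that the first $t$ iterates are defined and $\dist(P^t_0,E_1)<\epsilon$. Define $O'_k$ in the same way, using the condition $\dist(P_0^t,E_1)>2\epsilon$. Both sets are open, and $O_k$ is dense by Theorem \ref{main}.

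For a pair $(F,D)$ from Lemma \ref{hit}, the space $L(D+mV)$ is one-dimensional. Its generator vanishes at $p_1$ and not at $p_2$. So for generic pairs nearby, Equation \ref{orbit} puts $P_0^{mn}$ as close as we like to the line $E_2E_3$. Hence $O'_k$ is dense as well.

The polygons whose whole orbit is defined form a dense $G_\delta$ set. If such a polygon lies in all the sets $O_k$ and $O'_k$, then $P_0^t$ does not converge. The same holds for the other vertices by cyclic relabeling. This completes the proof.

\newpage

\end{document}
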